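\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\pr}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\oo}{\mathcal O}
\newcommand{\g}{\gamma}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\wt}{wt}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title{The Cornalba--Harris theorem without semistability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Stoppino's version of the Cornalba--Harris theorem to families whose fibres have unstable Hilbert point, with the best possible constant for each fibre. In every dimension we give a sharp lower bound for this constant. For canonical curves we compute it exactly in degree $h\geq 3$, apart from some cases of low genus. As an application we obtain slope inequalities for fibred surfaces and for fibrations of higher dimension.
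\end{abstract}

\section*{Introduction}

Cornalba and Harris \cite{CH} showed that the GIT semistability of the fibres of a family produces an effective divisor on its base. Stoppino \cite[Theorem 1.5]{St} extended their result from embeddings to arbitrary linear systems, as follows. Let $f\colon X\to T$ be a flat morphism, $L$ a line bundle on $X$, and $\F\subseteq f_*L$ a locally free subsheaf of rank $r$. Let $\G_h\subseteq f_*L^h$ be a locally free sheaf of rank $N$ which contains the image of $\sym^h\F$ and generically equals it. If the $h$-th generalised Hilbert point of a general fibre is semistable, then a multiple of $c_1(\G_h)-\frac{hN}{r}\,c_1(\F)$ is effective. Bost \cite{Bo} proved an analogue for Chow points. A survey, and a comparison with Xiao's method \cite{X}, can be found in \cite{BS}.

The hypothesis limits the method in two ways. The theorem says nothing about unstable fibres, and semistability is hard to check for a given $h$, even for canonical curves. These are stable for $h\gg0$ by the work of Mumford and Gieseker \cite{Mum,Gi}. Alper, Fedorchuk and Smyth \cite{AFS} proved that the \emph{general} canonical curve is semistable for all $h\geq2$. They also showed that bielliptic curves are unstable when $h$ is small compared with the genus, and they predicted that all smooth trigonal curves are semistable for $h\geq3$. For $h=2$, trigonal curves with positive Maroni invariant are unstable \cite{FJ}.

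We attach to any linear system a rational number $\tau_h\leq hN/r$, with equality exactly in the semistable case. Our main theorem (Theorem \ref{main}) says that a multiple of
\[
c_1(\G_h)-\tau_h\,c_1(\F)
\]
is effective if $\F$ is generically generated by global sections, and that for no fibre can $\tau_h$ be replaced by a larger number. In the semistable case the condition on $\F$ disappears, and we recover the theorem of \cite{St}. If the image of the fibre has dimension $d\geq 1$, we prove the sharp bound
\[
\tau_h\geq\binom{h+d}{d+1}+\frac{r-d-1}{r-d+1}\binom{h+d-1}{d+1}.
\]
Thus the method gives an explicit inequality for every family with integral general fibre.

Most of the paper is devoted to computing $\tau_h$ for a smooth canonical curve of genus $g$ (Theorem \ref{canon}). The $h$-th Hilbert point is stable unless the curve is a double cover of a curve of genus $\g$ with $g>(2h+1)\g$. In that case it is unstable, and $\tau_h=1+2h(h-1)\frac{g-1}{g-\g}$. We prove this for $h\geq5$ and $g\geq5$, for $h=4$ and $g\geq7$, and for $h=3$ and $g\geq169$. In particular the prediction of \cite{AFS} holds in this range. We do not settle the remaining genera; the bound $169$ comes from our estimates, and we know of no exception below it.

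For a relatively minimal fibred surface of genus $g\geq7$ whose general fibre is not a double cover with $g>9\g$, it follows that the slope is at least $\frac92-\frac{14}{3g}$. This improves the bounds $\frac{18(g-1)}{4g+3}$ of Lu and Zuo \cite{LZ} and $\frac{9(g-1)}{2g+1}$ of Bieri \cite{Bi}, which exclude the double covers with $g>4\g+1$. When the fibre is unstable, Theorem \ref{main} gives the sharp bound $4\frac{g-1}{g-\g}$ of Cornalba and Stoppino \cite{CS}. The semistable method gave this only with a correction term \cite[Proposition 3.2]{St}.

The proof of the main theorem uses covariants in place of invariants. It rests on the shifting trick from the theory of moment polytopes \cite{Br}, and is close in spirit to the work of Ramanan and Ramanathan \cite{RR}. To estimate $\tau_h$ we combine the filtrations by products of \cite{Mum,Gi}, the averaging of monomial bases of \cite{AFS}, and Castelnuovo's method.

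Section \ref{method} contains the main theorem and the general lower bound. In Section \ref{curves} we state the result on canonical curves, deduce the bounds on the slope, and carry out the part of the proof that does not involve double covers. Section \ref{double} completes the proof. We work over $\C$.

\section{The Cornalba--Harris method for unstable fibres}\label{method}

Let $Y$ be a variety and $V\subseteq H^0(Y,L)$ a linear system of dimension $r$. Fix $h\geq1$, let $V^h$ be the image of $\sym^hV$ in $H^0(Y,L^h)$, and put $N=\dim V^h$. The $h$-th generalised Hilbert point of \cite{St} is the linear form
\[
\varphi\colon W=\textstyle\bigwedge^N\sym^hV\longrightarrow\det V^h\cong\C .
\]
Take a basis $x_0,\dots,x_{r-1}$ of $V$ and real weights $w_0\geq\dots\geq w_{r-1}$. Let $\wt_h(x,w)$ be the largest total weight of a basis of $V^h$ made of monomials in the $x_i$. Such a basis is obtained by choosing monomials in order of decreasing weight. Hence $\wt_h(x,w)$ depends only on $w$ and on the flag $V_n=\langle x_0,\dots,x_n\rangle$.

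\begin{defi}
The \emph{$h$-th threshold} of $(Y,V)$ is
\[
\tau_h(Y,V)=\inf\frac{\wt_h(x,w)}{w_0+\dots+w_{r-1}},
\]
where the infimum is over all bases and all non-negative weights, not all zero.
\end{defi}

\begin{rem}\label{HM}
Constant weights show that $\tau_h\leq hN/r$. By the Hilbert--Mumford criterion, equality holds if and only if $\varphi$ is semistable for $SL(V)$. If the ratio exceeds $hN/r$ for all non-constant weights, then $\varphi$ is stable.
\end{rem}

\subsection{The theorem}

We write $S_\lambda$ for the Schur functor of a partition $\lambda=(\lambda_1\geq\dots\geq\lambda_r\geq0)$.

\begin{teo}\label{main}
Let $f\colon X\to T$ be a flat morphism of varieties and $L$ a line bundle on $X$. Let $\F\subseteq f_*L$ and $\G_h\subseteq f_*L^h$ be locally free of ranks $r$ and $N$, with $\G_h$ containing the image of $\sym^h\F$. Let $t\in T$ be a point at which the fibre of $\sym^h\F\to\G_h$ is the multiplication $\sym^hV\to V^h$ of a linear system $V$ on $X_t$. Put $\tau=\tau_h(X_t,V)$.

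There is an integer $m>0$, depending only on $h$, $r$ and $N$, such that $m\tau$ is an integer and, for some partition $\nu$ of $m(hN-r\tau)$, there is a homomorphism
\[
S_\nu\F\longrightarrow\mathcal M=(\det\G_h)^m\otimes(\det\F)^{-m\tau}
\]
which is non-zero at $t$. In particular:
\begin{enumerate}
\item[\upshape(1)] if the Hilbert point at $t$ is semistable, or if $\F$ is generated at $t$ by global sections, then $\mathcal M$ has a section not vanishing at $t$;
\item[\upshape(2)] if $T$ is a smooth projective curve and $\F$ is nef, then $\deg\G_h\geq\tau\deg\F$.
\end{enumerate}
Conversely, for every $(Y,V)$ and every $c>\tau_h(Y,V)$ there is a family over $\pr^1$ with general fibre $(Y,V)$, with $\F$ globally generated, and with $\deg\G_h<c\deg\F$.
\end{teo}

\begin{proof}
Let $\tau'$ be the supremum of $\lambda_r/m$ over all $m\geq1$ and all irreducible $GL(V)$-submodules $S_\lambda V\subseteq\sym^mW$ on which evaluation at $\varphi$ is not zero. We show that the supremum is attained and that $\tau'=\tau$.

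The invariants in $\sym W$ of a maximal unipotent subgroup form an algebra generated by finitely many homogeneous highest weight vectors $P_i$ \cite[Theorem 9.4]{Gr}. The highest weight vector of a submodule as above is non-zero at some translate of $\varphi$. Hence so is some monomial in the $P_i$ of the same degree and weight. Degrees and weights add under multiplication, so $\tau'$ is attained by one of the $P_i$. Replacing it by a power, we may take for $m$ the least common multiple of the degrees of the $P_i$.

Fix a submodule $S_\lambda V$ which attains $\tau'$, and any basis $x$ with weights $w\geq0$. Some weight vector of $S_\lambda V$ is non-zero at $\varphi$, and it has degree at least $\lambda_r$ in each $x_i$. Expanding it in products of Pl\"ucker coordinates, we find $m$ monomial bases of $V^h$ which together have degree at least $\lambda_r$ in each $x_i$. Therefore $\tau\geq\tau'$.

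Now let $c<\tau$ be rational. Choose positive integers $k,e,l$ with
\[
ke=l(hN-rc),\qquad e(r-1)\leq l(\tau-c);
\]
this is possible for $k$ large. Choose $v_1,\dots,v_k\in V$, any $r$ of which are independent. We claim that $\varphi^l\otimes v_1^e\otimes\dots\otimes v_k^e$ is semistable. Take a weighted basis, normalised by $w_{r-1}=0$. All but at most $r-1$ of the $v_i$ have a non-zero last coordinate. So our tensor has a non-zero coordinate of weight at least
\[
\bigl(l\tau-e(r-1)\bigr)\sum w_i\ \geq\ lc\sum w_i\ =\ \frac{lhN-ke}{r}\sum w_i ,
\]
which is the Hilbert--Mumford inequality. After multiplying $l$ and $e$ by a common factor, we obtain an $SL(V)$-equivariant map $(\sym^eV)^{\otimes k}\to\sym^lW$ whose image is not killed by $\varphi$. Comparing degrees, each component $S_\mu V$ of the source is sent to zero or to a copy of $S_\mu V\otimes(\det V)^{lc}$. Hence $\tau'\geq c$, and $\tau'=\tau$.

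Thus $S_\lambda V=S_\nu V\otimes(\det V)^{m\tau}$ for a partition $\nu$ of $m(hN-r\tau)$. Passing to associated bundles gives
\[
S_\nu\F\otimes(\det\F)^{m\tau}\hookrightarrow\sym^m\textstyle\bigwedge^N\sym^h\F\longrightarrow(\det\G_h)^m,
\]
and the composite is non-zero at $t$. In the semistable case $\nu=0$. If $\F$ is generated at $t$, or is nef, the same holds for $S_\nu\F$. This proves (1) and (2).

For the converse, choose integer weights $w\geq0$ with $\wt_h(x,w)<c\sum w_i$, and a point $p\in\pr^1$. On $Y\times\pr^1$ take the line bundle $L\boxtimes\oo(w_0p)$ and the sheaf $\F=\bigoplus x_i\,\oo(w_ip)$. The image $\G_h$ of $\sym^h\F$ has degree $\wt_h(x,w)$.
\end{proof}

When $\tau<hN/r$ some positivity of $\F$ is necessary, because twisting $L$ by a very negative line bundle on $T$ violates the inequality in (2).

\subsection{A lower bound for the threshold}

Fix a basis of $V$. By a \emph{family} we mean a random set of monomials of degree $h$ which are linearly independent in $V^h$; families can be mixed in given proportions. Let $\Lambda_n$ be the expected total degree of the family in $x_0,\dots,x_n$. Any independent set extends to a basis, so for non-negative weights, with $w_r=0$,
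\begin{equation}\label{abel}
\wt_h(x,w)\geq\sum_{n=0}^{r-1}(w_n-w_{n+1})\Lambda_n .
\end{equation}
To prove $\tau_h\geq c$, where $c\leq hN/r$, it is therefore enough to find for each flag a family with $\Lambda_n\geq(n+1)c$ for $n\leq r-2$. Strict inequalities with $c=hN/r$ give stability.

\begin{lem}\label{paths}
Let $A_1,\dots,A_e$ be spaces of rational functions on a curve, with ordered bases indexed by $0,\dots,a_i$. Put $a=\sum a_i$. For every monotone lattice path from $0$ to $(a_1,\dots,a_e)$ there are $a+1$ independent monomials in $A_1\cdots A_e$, one for each vertex, whose indices are at most the coordinates of that vertex. For a uniformly random path, the $i$-th coordinate takes each of its values on $(a+1)/(a_i+1)$ vertices on average.
\end{lem}

\begin{proof}
Orders of vanishing at a point show that $\dim AB\geq\dim A+\dim B-1$. So the product of subspaces attached to the $k$-th vertex has dimension at least $k$, and the monomials can be chosen one at a time. For the last claim, the steps in the other directions are distributed symmetrically among the $a_i+1$ gaps determined by the steps in the $i$-th direction.
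\end{proof}

We call the family given by the random path \emph{balanced}. In lower bounds for $\Lambda_n$ we may count each monomial as if its indices were equal to the coordinates of its vertex.

\begin{teo}\label{universal}
If the image of $Y$ under $V$ has dimension $d\geq1$, then
\[
\tau_h(Y,V)\geq\binom{h+d}{d+1}+\frac{r-d-1}{r-d+1}\binom{h+d-1}{d+1}.
\]
Equality holds for the cone over a rational normal curve of degree $r-d$.
\end{teo}

\begin{proof}
Replace $Y$ by the closure of its image and put $a=r-d$. Without changing the flag, we may assume that $x_{a+1},\dots,x_{r-1}$ span a general subspace of $V$ of dimension $d-1$. By Bertini's theorem they cut out an integral curve $C$ spanning a $\pr^a$, and they give regular parameters for $Y$ at the generic point of $C$.

For $0\leq j\leq h$ take a balanced family of $ja+1$ monomials of degree $j$ in $x_0,\dots,x_a$, independent on $C$. Multiply it by all monomials of degree $h-j$ in the remaining variables. The products are independent on $Y$, as one sees from the terms of lowest order along $C$. They are counted by the series $(1+(a-1)z)/(1-z)^{d+1}$. So each of the last $d-1$ variables occurs $\binom{h+d}{d+1}+(a-1)\binom{h+d-1}{d+1}$ times, which is at least the number in the statement. In degree $j$ each of $x_0,\dots,x_a$ is counted
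\[
\frac{j(ja+1)}{a+1}=\binom{j+1}2+\frac{a-1}{a+1}\binom j2
\]
times. Summing over the monomials in the last variables gives exactly the number in the statement, and we conclude by \eqref{abel}.

For the cone, give weight $1$ to the coordinates of the rational normal curve and weight $0$ to the others. The coordinate ring is graded by this weight, so every monomial basis has the weight just computed.
\end{proof}

The next statement should be compared with \cite[Corollary 1.6]{St}. Inequalities of the same shape are obtained by Xiao's method in \cite{CTV}.

\begin{cor}
Let $f\colon X\to T$ be a morphism from a projective variety onto a smooth curve, with integral general fibre of dimension $d\geq 1$. Let $L$ be a nef line bundle, and $\F\subseteq f_*L$ a nef subsheaf of rank $r$ which induces on the general fibre a generically finite map of degree $e$. Then
\[
L^{d+1}\geq 2e\,\frac{r-d}{r-d+1}\,\deg\F .
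\]
\end{cor}

\begin{proof}
Let $H$ be the tautological class on the image of $X$ in $\pr(\F)$. On a resolution of the map, $L$ and $H$ are nef and $L-H$ is effective, so $L^{d+1}\geq eH^{d+1}$. The image of $\sym^h\F$ has degree $H^{d+1}h^{d+1}/(d+1)!+O(h^d)$. Apply Theorems \ref{main} and \ref{universal} and let $h\to\infty$.
\end{proof}

\section{Canonical curves and the slope of fibred surfaces}\label{curves}

For a canonical curve of genus $g$ and $h\geq3$ we have $r=g$ and $N=(2h-1)(g-1)$. Put
\[
M=h(2h-1),\qquad \bar\tau=\frac{hN}{r}=M\,\frac{g-1}{g},\qquad \tau(\g)=1+2h(h-1)\frac{g-1}{g-\g}.
\]

\begin{teo}\label{canon}
Let $C$ be a smooth non-hyperelliptic curve of genus $g$, with its canonical system. Assume that $h\geq5$ and $g\geq5$, or $h=4$ and $g\geq7$, or $h=3$ and $g\geq169$.
\begin{enumerate}
\item[\upshape(1)] If $C$ is not a double cover of a curve of genus $\g$ with $g>(2h+1)\g$, then its $h$-th Hilbert point is stable, and $\tau_h=\bar\tau$.
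\item[\upshape(2)] Otherwise the $h$-th Hilbert point is unstable, and $\tau_h=\tau(\g)$ for the least such $\g$.
\end{enumerate}
\end{teo}

\begin{cor}\label{slope}
Let $f$ be a relatively minimal fibred surface of genus $g$, let $\chi_f=\deg f_*\omega_f$, and let $C$ be a smooth non-hyperelliptic fibre. Take $h=4$ and $g\geq7$, or $h=3$ and $g\geq169$. If $C$ is as in case {\upshape(1)}, then respectively
\[
K_f^2\geq\Bigl(\frac92-\frac{14}{3g}\Bigr)\chi_f,\qquad K_f^2\geq\Bigl(\frac{14}3-\frac5g\Bigr)\chi_f .
\]
If $C$ is as in case {\upshape(2)}, then $K_f^2\geq4\frac{g-1}{g-\g}\chi_f$.
\end{cor}

\begin{proof}
The sheaf $f_*\omega_f$ is nef \cite{Fu}, and $\deg f_*\omega_f^h=\binom h2K_f^2+\chi_f$. Apply Theorem \ref{main}(2).
\end{proof}

\subsection{Products of linear systems}

Consider finite dimensional spaces of rational functions, containing $1$, on a curve of positive genus. We call such a space $A$ \emph{birational} if it generates the function field. We write $\deg A$ for the degree of the base point free series that it defines.

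\begin{lem}\label{products}
Let $\dim A=n+1$.
\begin{enumerate}
\item[\upshape(a)] If $A$ lies in a subfield $E$, and the $E$-span of $B$ has dimension $k$, then $\dim AB\geq\dim B+kn$.
\item[\upshape(b)] Let $A$ be birational and $B=B_1\cdots B_e$, where $e'$ factors are birational of dimension greater than $n+1$ and the others equal $A$. Then
\[
\dim AB\geq\dim B+\min\{\deg A,\ n+e(n-1)+e'\}.
\]
\item[\upshape(c)] If $B$ is birational and $\dim B>n+1$, then $\dim AB\geq\dim B+\min\{\deg A,2n\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Filter the $E$-span of $B$ by a complete flag of $E$-subspaces spanned by elements of $B$. The $k$ graded pieces of $B$ are non-zero, and multiplication by $A$ increases the dimension of each by at least $n$.

(b) Let $Z$ be the set of the $\deg A$ moving zeros of a general $x\in A$. Restriction to $Z$ kills $xB$, so it suffices to bound $\dim(AB)|_Z$. The monodromy of $Z$ is the full symmetric group \cite[III.1]{ACGH}. Hence, if a fixed space $B'$ has $\dim B'|_Z=b'$, any $b'$ points of $Z$ impose independent conditions on it. By multiplying functions which separate points we get
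\[
\dim(B'B'')|_Z\geq\min\{\deg A,\ \dim B'|_Z+\dim B''|_Z-1\}.
\]
We have $\dim A|_Z=n$. Suppose that $B_i$ is birational of dimension at least $n+2$. Any $n$ points of $Z$ are general points of the curve. By the general position theorem, the span of their images under $B_i$ contains no further point of the image curve. As $\deg A>n$, we get $\dim B_i|_Z\geq n+1$, and (b) follows.

(c) Use (b) if $A$ is birational, and (a) with $k\geq2$ otherwise.
\end{proof}

From now on we fix a flag in $V=H^0(C,\omega_C)$. Dividing by $x_0$, we regard the $V_n$ as subspaces of $\K=\C(C)$. Put $d_n=\deg V_n$. Clifford's theorem gives $d_n\geq2n+1$ for $1\leq n\leq g-2$. If $V_n$ is birational, Castelnuovo's bound \cite[III.2]{ACGH} gives
\begin{equation}\label{cast}
d_n\geq2n+2\ \text{ if } g\geq\max\{7,n+4\},\qquad d_n\geq3n\ \text{ if } g>3n .
\end{equation}
Let $s\geq1$ be the last index for which $V_s$ is not birational. Put
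\[
E=\C(V_s),\qquad t=s+1,\qquad y=x_t,
\]
so that $\K=E(y)$. We measure a family by its \emph{defects} $\delta_n=(n+1)M-\Lambda_n$.

Consider a chain of products of $h$ members of the flag, each obtained from the previous one by enlarging some factors. A set of independent monomials from the first product can be extended to a basis of that product, then to a basis of the next one, and so on. If a product $B$ in the chain has $e$ factors contained in $V_n$, then at least $\dim B$ of the resulting monomials have degree at least $e$ in $x_0,\dots,x_n$. Summing over $e$ bounds $\Lambda_n$. The \emph{diagonal chain}, made of the $V_n^{h-c}V_{n+1}^c$, and the \emph{lexicographic chain up to $j$}, made of the $V_0^{h-1-c}V_nV_j^c$ with $n\leq j$, give respectively
\begin{equation}\label{chains}
\Lambda_n\geq\sum_{c=0}^{h-1}\dim V_n^{h-c}V_{n+1}^c,\qquad\qquad\Lambda_n\geq\sum_{c=0}^{h-1}\dim V_nV_j^c .
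\end{equation}

Let $\max\{t,3\}\leq n\leq g-2$. Applying Lemma \ref{products}(b) to one factor at a time, the larger factors first, we find
\begin{equation}\label{boxes}
\dim V_n^{h-c}V_{n+1}^c\geq(2h-1)n+h-2+\epsilon_c .
\end{equation}
Here $\epsilon_0=0$ and $\epsilon_1=2$. For $c\geq2$ we have $\epsilon_c=2c-1$ if $n\leq g-3$, and $\epsilon_c=c+1$ if $n=g-2$. For $c\geq1$ the estimate also holds when $n=t=2$. So along the diagonal chain
\begin{equation}\label{diag}
\delta_n\leq3h-2\quad(\max\{t,3\}\leq n\leq g-3),\qquad\delta_{g-2}\leq\binom{h+1}2+1\quad(\text{if } t\leq g-2).
\end{equation}

The next lemma reduces the problem to the beginning of the flag. We keep the assumptions of Theorem \ref{canon} on $g$ and $h$.

\begin{lem}\label{head}
Suppose that for some $j\geq\max\{t,3\}$ there is a family of monomials in $x_0,\dots,x_j$ with
\[
\delta_0\leq\binom{h+1}2-1,\qquad\delta_n\leq h(h-1)-1\quad(0<n<j).
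\]
Then there is a family with $\Lambda_n>(n+1)\bar\tau$ for all $n\leq g-2$.
\end{lem}

\begin{proof}
Put $\xi=(n+1)/g$. Extend the given family along the diagonal chain, starting from $V_j^h$. It then satisfies \eqref{diag} for $n\geq j$, and $\Lambda_n-(n+1)\bar\tau=M\xi-\delta_n$.

A second family comes from the lexicographic chain up to $g-1$. Let $1\leq n\leq g-2$. Lemma \ref{products}(c) gives $\dim V_nV\geq g+2n$. For $c\geq2$ we have $V^c=H^0(\omega_C^c)$. The base point free pencil trick, for a general pencil in $V_n$, gives $\dim V_nV^c\geq\dim V^c+d_n$, with a loss of $1$ only if $c=2$ and $d_n=2g-2$. In all cases the increase is at least $2n+1$. So the second family has $\Lambda_n\geq(h-1)^2(g-1)+(2h-1)n+h$, that is,
\[
\Lambda_n-(n+1)\bar\tau\geq R\,\bigl(h-1-(2h-1)\xi\bigr),\qquad R=(h-1)(g-1)-1 .
\]
For $n=0$ we must subtract $h-2$ from the right-hand side.

Mix the two families in the proportion $1:\theta h/R$. It suffices that
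\[
\delta_n<(1-\theta)M\xi+\theta h(h-1),
\]
with $\theta h(h-2)/R$ subtracted on the right when $n=0$. For $h\geq4$ this holds with $\theta=1$. For $h=3$ take $\theta=5/6$, so that the right-hand side is $5+5\xi/2$; it remains greater than $5$ after the correction at $n=0$. If $j\leq n\leq g-4$, then \eqref{cast} improves \eqref{boxes} by $1$ for $c=1,2$, so $\delta_n\leq5$. For $n\geq g-3$ we have $\delta_n\leq7<5+5\xi/2$.
\end{proof}

\subsection{Covers of degree at least three}

\begin{prop}\label{three}
If $[\K:E]\geq3$, there is a family with $\Lambda_n>(n+1)\bar\tau$ for all $n\leq g-2$.
\end{prop}

\begin{proof}
We verify the hypothesis of Lemma \ref{head}. Since $3s\leq d_s\leq2g-2$, we have $s\leq g-3$. Apply Lemma \ref{paths}, with the diagonal path, to $V_s^h$, $yV_s^{h-1}$ and $y^2V_s^{h-2}$. As $1,y,y^2$ are independent over $E$, the three sets together form an independent set $\Sigma$ of $3(h-1)s+3$ monomials. For $n<s$ it has $\Lambda_n\geq\sum_{e=h-2}^h\bigl(e^2n+\binom{e+1}2\bigr)$, so
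\begin{equation}\label{rows}
\delta_n\leq\binom{h+1}2-1-n(h^2-5h+5)\qquad(n<s).
\end{equation}

\noindent\emph{(1) Suppose $h\geq4$.} We take $j=t+1$. By \eqref{rows}, only $\delta_s$ and $\delta_t$ need attention.

Some monomial of $V_s^{h-1}V_{t+1}$ is independent of $\Sigma$. Indeed, if $V_{t+1}\subseteq E+Ey$, then Lemma \ref{products}(a) shows that this product has dimension at least $(2h-1)s+3$, while the span of $\Sigma$ meets $E+Ey$ in dimension $(2h-1)s+2$. Otherwise the product has dimension at least $s+3+3(h-1)s>|\Sigma|$.

Add such a monomial to $\Sigma$. Extend the set along the products $V_s^{h-c}V_t^{c-1}V_{t+1}$ for $2\leq c\leq h$, and then along the $V_t^{h-c}V_{t+1}^c$. By Lemma \ref{products}(b) and (a),
\[
\Lambda_s\geq(hs+1)+\bigl((2h-1)s+3\bigr)+\sum_{c=2}^{h-1}\bigl(3t+2+(c-2)(2t+1)+3(h-c)s\bigr).
\]
Hence $\delta_s\leq\frac12(h^2+3h-6)-\frac s2(h-1)(h-4)\leq4h-5\leq h(h-1)-1$.

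For $\Lambda_t$ we have the diagonal estimate, with the term $c=0$ of \eqref{boxes} replaced by $|\Sigma|$. This adds $(h-2)(3-s)$ to the bounds in \eqref{diag}, which is harmless if $s\geq3$. If $s\leq2$ we get $\delta_t\leq5h-6$, except that for $g=5$, $s=2$ we get $\delta_t\leq\binom{h+1}2+h-1$. Both bounds suffice for $h\geq5$. If $h=4$ and $s\leq2$, then $d_t\geq2t+2$ by \eqref{cast}. The last multiplication by $V_t$ therefore improves \eqref{boxes} by $1$ for $c=1,2,3$, and $\delta_t\leq11$.

\medskip
\noindent\emph{(2) Suppose $h=3$ and $s\leq17$.} Take $j=3s+5\leq56$. By \eqref{cast}, $d_n\geq3n$ for $t\leq n\leq j$. Extend $\Sigma$ along the diagonal chain, from $V_t^3$ to $V_j^3$. We have $\Lambda_s\geq14s+6$, so with \eqref{rows} we get $\delta_n\leq9+n$ for $n\leq s$. For $t\leq n<j$, Lemma \ref{products}(b) gives $\Lambda_n\geq(6n-2)+(6n+1)+(6n+3)$, so $\delta_n\leq13-3n$.

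The lexicographic chain up to $j$ gives $\Lambda_n\geq(n+1)+(j+1+2n)+(3j+3n)$ for $n<j$, that is, $\delta_n\leq9n-12s-7$. Mixing the two families in the proportion $3:1$ gives $\delta_n\leq5$ for all $n<j$.

\medskip
\noindent\emph{(3) Suppose $h=3$ and $s\geq18$.} Put $p_n=\dim(V_n\cap E)$ and $q_n=n+1-p_n$. Let $j$ be the first index such that $4q_j\geq p_j+7$ or $V_j\not\subseteq E+Ey$. It exists, because $3(p_{g-1}-1)\leq2g-2$ gives $p_{g-1}\leq2q_{g-1}+1$. Also $j>t$.

Let $A=V_j\cap(E+Ey)$, which is $V_j$ or $V_{j-1}$. Put $U=A\cap E$ and $Q=A/U$, of dimensions $p\geq19$ and $q$. We regard $Q$ as a subspace of $E$ by taking the coefficient of $y$, and we choose the $x_n$ so that they include a basis of $U$. Take balanced families in $U^3$, $U^2Q$ and $UQ^2$, of sizes $3p-2$, $2p+q-2$ and $p+2q-2$. Their union is independent, as the leading coefficients in $y$ show. Its total degrees in the variables of $U$ and of $Q$ are
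\[
14p+4q-12\qquad\text{and}\qquad4p+5q-6,
\]
and each is counted as evenly spread. It is enough to make these at least $15p-5$ and $15q$, for then $\delta_n\leq5$ for all $n<j$.

If $A=V_j$, then $p+7\leq4q\leq p+10$. The first inequality gives the first bound. The second inequality gives $10q\leq4p-6$, which is the second bound (for $p=19,20$ use $q\leq7$).

If $A=V_{j-1}$, then $4q\leq p+6$. With probability $(p+7-4q)/(3p-2q)$, replace the family in $UQ^2$ by a balanced family in $x_jU^2$. The replacement raises the first degree by $3p-2q$, and lowers the second by $2p+4q-4\leq\frac52(3p-2q)$. So the first degree becomes $15p-5$ on average, and the second is at least $4p+5q-6-\frac52(p+7-4q)\geq15q$.
\end{proof}

\section{The threshold of double covers}\label{double}

Suppose that $C$ is a double cover of a curve $\Gamma$ of genus $\g\geq1$. Put
\[
\ell=g-\g,\qquad N'=(h-1)(g-1)+\g-1,\qquad M_0=h^2+(h-1)^2=M-(h-1).
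\]
Then $\ell\,\tau(\g)=hN-N'=M_0\ell+2h(h-1)(\g-1)$. Moreover
\begin{equation}\label{sign}
g\ell\bigl(\bar\tau-\tau(\g)\bigr)=g(N'-\g\bar\tau)=(h-1)(g-1)\bigl(g-(2h+1)\g\bigr)-\ell .
\end{equation}
Since $h\geq3$, this is positive if $g>(2h+1)\g$ and negative otherwise.

The anti-invariant forms make up a subspace $V^-\subseteq V$ of dimension $\ell$. It is the pull-back of the space of sections of a line bundle of degree $g-1$ on $\Gamma$. Hence $\dim(V^-)^h\leq h(g-1)+1-\g=N-N'$. Give weight $1$ to $V^-$ and weight $0$ to a complement. Every monomial basis then has weight at most $hN-N'$, so
\begin{equation}\label{upper}
\tau_h\leq\tau(\g).
\end{equation}

We return to the flag of Section \ref{curves} and treat the case left open there.

\begin{prop}\label{two}
Suppose that $[\K:E]=2$. Let $\g$ be the genus of $E$, and $\tau=\min\{\bar\tau,\tau(\g)\}$. There is a family with $\Lambda_n\geq(n+1)\tau$ for all $n\leq g-2$, and the inequalities are strict if $g\leq(2h+1)\g$.
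\end{prop}

\begin{proof}
Write $E=\C(\Gamma)$. As $C$ is not hyperelliptic, $\g\geq1$ and $s\geq2$. Put $U=V\cap E$ and choose the $x_n$ so that they include a basis of $U$. Let $U_i$ be the induced flag, with $\dim U_i=i+1$; thus $U_i=V_i$ for $i\leq s$. Let $\Lambda_i'$ be the expected degree of a family in the variables of $U_i$, so that $\Lambda_i'=\Lambda_i$ for $i\leq s$. Let $s'$ be the last index for which $U_{s'}$ is not birational on $\Gamma$. Then $1\leq s'<s$ and $4s'\leq2g-2$.

For $e=h$ and $e=h-1$, take balanced families in $U_{s'}^e$ and $x_{s'+1}U_{s'}^{e-1}$, and extend their union along the diagonal chain of $U$ in degree $e$. Multiply the monomials of degree $h-1$ by $y$. We call the union of the two sets the \emph{basic family}. Lemma \ref{paths} gives
\begin{equation}\label{low}
\Lambda_i'\geq(i+1)\Bigl(M_0+\frac{s'-1}{s'+1}\bigl((h-1)^2+(h-2)^2\bigr)\Bigr)\qquad(i\leq s').
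\end{equation}
For $i>s'$ put $\g_i=\min\{\g,i-1\}$. On $\Gamma$ we have $\deg U_i\geq\min\{2i,i+\g\}$ by Clifford and Riemann--Roch. So Lemma \ref{products}(b) gives
\begin{equation}\label{ubox}
\dim U_i^{e-c}U_{i+1}^c\geq1+ei+c+(e-1)\g_i ,
\end{equation}
and therefore
\begin{equation}\label{high}
\Lambda_i'\geq(i+1)M_0+(h-1)^2(2\g_i-1)\qquad(i>s').
\end{equation}
If the chains stop at $U_i^e$, the last bound must be lowered by $(h-1)^2$. If $s'=1$, then Lemma \ref{products}(a) gives $\dim U_1^{e-c}U_2^c\geq3c+2(e-c)$ for $c\geq1$, whence $\Lambda_1\geq2M_0+(h-2)^2$.

Put $i_0=(h-1)(2\g-1)$. It follows from \eqref{low} and \eqref{high} that
\begin{equation}\label{good}
\Lambda_i'\geq(i+1)M\qquad\text{if }3\leq i<i_0\text{ or }3\leq i\leq s'.
\end{equation}

\noindent\emph{(1) Suppose $\g=1$.} Here $\tau(\g)=M_0$. Stop the basic family at $U_s$, and extend it along the diagonal chain of $V$ from $V_t^h$ on. For $n\leq s$ we have $\Lambda_n\geq(n+1)M_0$. For $t\leq n\leq g-3$, \eqref{diag} gives $\delta_n\leq3h-2<(n+1)(h-1)$, so $\Lambda_n>(n+1)M_0$. For $n=g-2\geq t$ it gives $\Lambda_n>(n+1)\bar\tau$. If $g\leq2h+1$, then $M_0>\bar\tau$, so all the inequalities are strict.

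\medskip
\noindent\emph{(2) Suppose $\g\geq2$ and $s<i_0$.} Stop the basic family at $U_s$. Then $\delta_0\leq h-1$, $\delta_1\leq2h-2$, and $\delta_n\leq2$ for $2\leq n<s$. If $s\geq3$, then $\delta_s\leq(h-1)^2$. If $s=2$, then $\delta_s\leq3(h-1)$. For $h=3$ this last bound improves to $3$, because a plane curve of genus $\g\geq2$ lies on no cubic and so $\dim V_2^3=10$. Thus Lemma \ref{head} applies with $j=t$.

\medskip
\noindent\emph{(3) Suppose $\g\geq2$ and $s\geq i_0$.} Both $U$ and $V^-$ are intersections of $V$ with one-dimensional $E$-subspaces of $\K$. They meet non-trivially because $\dim U>\g$, so they coincide. Hence $\dim U=\ell$ and $g\geq\g+i_0+1\geq3h$. In particular $\tau>M_0$. We modify the basic family at its beginning and at its end.

\smallskip
\emph{The beginning.} We arrange that, for $i<i_0$ and for $i\leq s'$,
\begin{equation}\label{begin}
\Lambda_i>(i+1)\tau .
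\end{equation}
If $s'\geq3$, or if $s'=2$ and $h\geq4$, this already holds by \eqref{low} and \eqref{good}. Otherwise, with probability $1/8$, replace the parts of the family up to $U_j^h$ and $yU_j^{h-1}$ by those given by the lexicographic chains up to $j$. Here $j=9$ if $h=3$ and $\g\geq7$, and $j=5$ in the other cases. Then $j\leq i_0$, and the bounds for $i\geq j$ are unaffected. By \eqref{chains}, \eqref{ubox} and Lemma \ref{products}(c), the lexicographic chains give
\[
\Lambda_i\geq2(i+1)+(h-1)^2(j+2)+(2h-3)\bigl(i+\min\{i,2\}-1\bigr)\qquad(i<j).
\]
For $j=9$ the mixture has $8\delta_0\leq-14$, $\delta_1\leq0$, and $8\delta_i\leq64-32i$ for $2\leq i\leq8$. For $j=5$ the numbers $8\delta_0,\dots,8\delta_4$ are at most
\begin{gather*}
-5h^2+22h-19,\qquad-10h^2+52h-50,\qquad-8(h-1)(h-4),\\
(h-1)(52-20h),\qquad(h-1)(58-18h).
\end{gather*}
So $\delta_i\leq0$ for $i<j$, unless $h=3$ and $\g\leq6$. In that case $\delta_i\leq i+1$, that is, $\Lambda_i\geq14(i+1)$, while $\tau\leq13+12(\g-1)/\ell<14$. This proves \eqref{begin}.

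\smallskip
\emph{The end.} Regard $Q=V/U$ as a subspace of $\K/E\cong E$, with induced flag $Q_1\subset\dots\subset Q_\g$, where $Q_1$ is spanned by $y$. Put
\[
\sigma=\frac{2(h-1)}{\tau-M_0},\qquad i_k=\max\bigl\{i_0,\ \ell-1-\lfloor\sigma(\g-k)\rfloor\bigr\}\quad(1\leq k<\g).
\]
All the $i_k$ exceed $(g-1)/2\geq s'$. Indeed, if $g\leq(2h+1)\g$, then $2i_0-g\geq(2h-5)\g-2(h-1)\geq0$; for $h=3$ we use $\g\geq g/7$. If $g>(2h+1)\g$, then $\sigma=\ell/(h(\g-1))$ and $\ell>6\g$, so $i_1\geq2\ell/3-1>(g-1)/2$.

The part of the family involving $y$ was built along a chain of products $BQ_1$, with $B$ a product of $h-1$ members of the flag of $U$. We now enlarge the last factor from $Q_k$ to $Q_{k+1}$ when $B$ reaches $U_{i_k}^{h-1}$. From $U_{i_1}^{h-1}$ on, $B$ is birational on $\Gamma$ and has dimension greater than $\g$. Since $\deg Q_k\geq2(k-1)$, Lemma \ref{products}(c) gives
\begin{equation}\label{qbox}
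\dim BQ_k\geq\dim B+2(k-1).
\end{equation}
By \eqref{ubox} and \eqref{qbox}, we obtain at least $N-N'$ monomials in $U^h$ and at least $N'$ in $U^{h-1}Q$. So they form a basis of $V^h$. Its degree is $\ell\,\tau(\g)$ in the variables of $U$, and $N'$ in those of $Q$.

Let $i_0\leq i\leq\ell-2$ and $i>s'$, and put $c=\ell-1-i$. At most $c/\sigma$ of $i_1,\dots,i_{\g-1}$ exceed $i$, and each of the others adds $2(h-1)$ to \eqref{high}. Hence the degree in the last $c$ variables of $U$ satisfies
\begin{equation}\label{tailU}
\ell\,\tau(\g)-\Lambda_i'\leq cM_0-(h-1)^2+2(h-1)c/\sigma<c\,\tau .
\end{equation}
For $1\leq k<\g$, the degree in the last $\g-k$ variables of $Q$ is at most
\begin{equation}\label{tailQ}
N'-\dim U_{i_k}^{h-1}Q_k\leq(h-1)(\ell-1-i_k)+2(\g-k).
\end{equation}

Assume first that $g>(2h+1)\g$, so $\tau=\tau(\g)$. By \eqref{begin} and \eqref{tailU}, $\Lambda_i'\geq(i+1)\tau$ for every $i$. Since $\sigma\leq2\ell/(3\g)$, $\ell>6\g$ and $N'\geq(h-1)\ell$, we have $(h-1)\sigma+2\leq N'/\g$. By \eqref{tailQ}, the degree in the first $k$ variables of $Q$ is then at least $kN'/\g$, and $N'/\g>\tau$ by \eqref{sign}. Adding the two estimates gives $\Lambda_n\geq(n+1)\tau$ for all $n$.

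Assume now that $g\leq(2h+1)\g$, so $\tau=\bar\tau$. We claim that $\ell-1-i_k\leq(h+2)(\g-k)$. For $\g=2$ this follows from $\ell\leq4h$ and $i_1\geq3(h-1)$. For $\g\geq3$ we have $g\geq5h-1$, so $\tau-M_0=h-1-M/g>(3h-5)/5$ and $\sigma<5$. Thus \eqref{tailQ} is at most $(h^2+h)(\g-k)<(\g-k)\tau$. The degree in all $\g$ variables of $Q$ is $N'<\g\tau$, by \eqref{sign}. Together with \eqref{tailU}, this shows that for $i_0\leq n\leq g-2$ the degree in $x_{n+1},\dots,x_{g-1}$ is less than $(g-1-n)\tau$. The total degree is $g\tau$, so $\Lambda_n>(n+1)\tau$. For $n<i_0$ we use \eqref{begin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canon}]
Every flag is covered by Proposition \ref{three} or by Proposition \ref{two}. In case (1) they give $\Lambda_n>(n+1)\bar\tau$ for all $n\leq g-2$, so the Hilbert point is stable by \eqref{abel} and Remark \ref{HM}.

In case (2), let $\g$ be the least genus of a quotient of $C$ by an involution. By \eqref{sign} we have $\tau(\g)<\bar\tau$. Since $\tau(\g)$ increases with $\g$, the two propositions give $\tau_h\geq\tau(\g)$. The opposite inequality is \eqref{upper}, and the Hilbert point is unstable by Remark \ref{HM}.
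\end{proof}

\end{document}
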